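# Boundedness of K-semistable Fano fibrations and of Kähler–Ricci shrinkers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the boundedness conjecture of Sun and Zhang: K-semistable polarized Fano fibrations of fixed dimension, with weighted volume bounded below, form a bounded family. Consequently, complete Kähler–Ricci shrinkers of a given dimension have finitely many deformation types, diffeomorphism types, entropies and volume growth constants. No curvature assumption is needed. The proof applies Prokhorov's method of plt blow-ups to the relative anticanonical cone.

## 1. Introduction

We work over $\mathbb C$. A *Kähler–Ricci shrinker* is a complete Kähler manifold $(X^n,\omega)$ with a function $f$ such that $\xi=J\nabla f$ is holomorphic and
$$\operatorname{Ric}\omega+\sqrt{-1}\partial\bar\partial f=\omega,\qquad \Delta_\omega f+f-|\nabla^{1,0}f|^2=0. \tag{1}$$
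The second equation normalizes $f$. Compact shrinkers are Fano manifolds, so they are bounded by the theorem of Kollár–Miyaoka–Mori [KMM].

Sun and Zhang [SZ] proved that every shrinker is a *polarized Fano fibration*. As part of their K-moduli conjecture [SZ, §6], they proposed the following.

**Conjecture (Sun–Zhang).** K-semistable polarized Fano fibrations of dimension $n$ and weighted volume at least $\varepsilon>0$ form a bounded family.

### Previous results

* Jiang [Ji] proved the case of Fano varieties with $\xi=0$. Xu and Zhuang [XZ2] proved the case of Fano cones.
* Han, Qi and Zhuang [HQZ] used relative cones to bound fibration germs *up to degeneration*, assuming a lower bound on their log canonical volume. Stable degeneration of fibration germs is proved in [HMQ].
* Shrinkers of complex dimension two are classified, by work of Bamler, Cifarelli, Conlon, Deruelle, Sun, Li and Wang; see [LW].
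* In every dimension, Zhang [Zh] bounded the weighted volume of smooth shrinkers from below. He conjectured a uniform bound for $\lim_{\rho\to\infty}\rho^{-2k}\operatorname{Vol}B(p,\rho)$, where $2k$ is the order of volume growth, and proved it for $k=1$ and $k=n$.
* Esparza and Zhang [EZ] proved that shrinkers are K-polystable, and that the critical values of $f$ are uniformly bounded.

To my knowledge, the conjecture was open in general. So was the finiteness of diffeomorphism types of noncompact shrinkers for $n\ge3$.

### New results

The definitions are recalled in §2.

**Theorem A.** Fix positive integers $n,q$ and $\varepsilon>0$. Consider the K-semistable polarized log Fano fibrations $((X,\Delta)\to Y,\xi)$ with $\dim X=n$, $q\Delta$ integral and $\mathbb W(\xi)\ge\varepsilon$.

There are finitely many flat $\mathbb Q$-Gorenstein families of log Fano fibrations $(\mathcal X,\Delta_{\mathcal X})\to\mathcal Y\to B$ over varieties $B$, each with a fibrewise action of a torus $T_B$ and a fixed vector $\xi_B\in N_{\mathbb R}(T_B)$, such that each of these fibrations is isomorphic to a fibre, with $\xi=\xi_B$. In particular, $\mathbb W(\xi)$ takes finitely many values.

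The case $\Delta=0$ is the conjecture.

**Theorem B.** Fix $n$.

1. The pairs $(X,\xi)$ underlying $n$-dimensional Kähler–Ricci shrinkers are fibres of finitely many smooth families as in Theorem A. There are finitely many diffeomorphism types of $X$.
2. The measure $f_*(\omega^n/n!)$ on $\mathbb R$ takes finitely many values. So do the entropy, the set of critical values of $f$, and the constant $\lim\rho^{-2k}\operatorname{Vol}B(p,\rho)$.

Part (2) gives Zhang's conjectured bound for every $k$.

K-semistability cannot be dropped from Theorem A, even for smooth $X$. Consider the conic bundles
$$\{x_0^2+ax_1^2+bx_2^2+c^kx_1x_2=0\}\subset\mathbb P^2\times\mathbb A^3_{a,b,c}.$$
They are smooth and admit polarizations, so their weighted volumes are bounded below by [Zh]. Their discriminants $4ab=c^{2k}$ are unbounded.

The constants in this paper are not explicit, and we do not construct the moduli space.

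### Method

Prokhorov [Pr] bounds exceptional contraction germs as follows. He takes a boundary at its log canonical threshold and extracts one lc place by a plt blow-up. He then transfers information from the log Fano exceptional divisor back to the germ.

We use this idea twice, on the relative anticanonical cone $C$.

* A plt blow-up with bounded exceptional divisor, supplied by [XZ2], bounds the degrees of the generators of $\mathcal O(C)$ from **above** (§§3–4).
* Plt blow-ups computing log canonical thresholds give test configurations. K-semistability then bounds the same degrees from **below** (§5).

The two bounds together bound $C$ itself, rather than a degeneration of it.

## 2. Definitions and quoted results

### Fano fibrations

A *log Fano fibration* is a projective morphism $\pi:(X,\Delta)\to Y$ such that $Y$ is affine, $\pi_*\mathcal O_X=\mathcal O_Y$, $(X,\Delta)$ is a klt pair with rational coefficients, and $L=-(K_X+\Delta)$ is ample. We allow $Y$ to be a point and $\pi$ to be birational. Choose $r$ with $rL$ Cartier and put
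$$R=\bigoplus_{m\in r\mathbb Z_{\ge0}}R_m,\qquad R_m=H^0(X,mL).$$

Let a torus $T$ act effectively on $(X,\Delta)$. It acts canonically on $R_m=\bigoplus_\alpha R_{m,\alpha}$. Suppose that $R_{0,0}=\mathbb C$. A *polarization* is a vector $\xi\in N_{\mathbb R}(T)$ with $\langle\alpha,\xi\rangle>0$ for every nonzero weight $\alpha$ of $R_0$. Such vectors form the open convex *Reeb cone*. For a polarized fibration, $Y$ has a vertex $o$, which lies in every nonempty closed invariant subset.

For an invariant subspace $V\subset R_m$ put
$$|V|_m=m^{-n}\sum_\alpha e^{-\langle\alpha,\xi\rangle/m}\dim V_\alpha .$$
The *weighted volume* [SZ, §5] is
$$\mathbb W(\xi)=\lim_m|R_m|_m=\int e^{-\langle x,\xi\rangle}\,\mathrm{DH}(dx)\in(0,\infty),$$
where $\mathrm{DH}=\lim m^{-n}\sum_\alpha\dim R_{m,\alpha}\,\delta_{\alpha/m}$. By convexity, the convergence is locally uniform on the Reeb cone, and first derivatives converge.

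A *special test configuration* is a $T\times\mathbb G_m$-equivariant flat $\mathbb Q$-Gorenstein family of log Fano fibrations over $\mathbb A^1_t$, polarized by $\xi$, which is the product family over $t\neq0$. Let $\eta$ generate the $\mathbb G_m$-action, with $t$ of weight $-1$, and let $X_0$ be the central fibre. The fibration is *K-semistable* [SZ, §5] if
$$\operatorname{Fut}=\frac{d}{d\tau}\Big|_{\tau=0}\mathbb W_{X_0}(\xi+\tau\eta)\ \ge\ 0$$
for every special test configuration. When $Y$ is a point and $\xi=0$, this is a positive multiple of the usual Futaki invariant.

### Singularities

Let $z\in(Z,D)$ be a $d$-dimensional klt germ, with log discrepancy function $A$. Its *local volume* is
$$\widehat{\operatorname{vol}}(z,Z,D)=\inf_v A(v)^d\operatorname{vol}(v),$$
where $v$ runs over valuations centred at $z$ with $A(v)<\infty$.

A *plt blow-up* is a projective birational morphism $\mu:Z'\to Z$, an isomorphism away from $z$, such that $S=\mu^{-1}(z)$ is a prime divisor, $-S$ is ample and $(Z',D'+S)$ is plt. Here $D'$ is the strict transform of $D$. The divisor $S$ is called a *Kollár component*.

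We write $\operatorname{ord}_z g=\max\{j:g\in\mathfrak m_z^j\}$. Besides adjunction, vanishing, and lower semicontinuity of log canonical thresholds, we use the following results.

**(Q1)** [XZ1, Cor. 1.4] The Cartier index at $z$ of a $\mathbb Q$-Cartier Weil divisor is at most $d^d/\widehat{\operatorname{vol}}(z,Z,D)$.

**(Q2)** [XZ2, Thm. 1.3] Suppose that $qD$ is integral and $\widehat{\operatorname{vol}}(z,Z,D)\ge\varepsilon$. Then the embedding dimension and multiplicity of $Z$ at $z$ are bounded in terms of $d,q,\varepsilon$. So is the log discrepancy of some Kollár component.

**(Q3)** [Bi] For projective $\delta$-lc log Fano pairs $(S,D_S)$ of fixed dimension, there is a uniform $\theta\in(0,1]$ such that $(S,D_S+\theta G)$ is lc whenever $0\le G\sim_{\mathbb Q}-(K_S+D_S)$.

**(Q4)** [Ko], [Fu] Let $(X,\Delta)$ be klt and projective over an affine variety. Let $M$ be ample and Cartier, with $M-(K_X+\Delta)$ ample. Then a multiple of $M$, depending only on $\dim X$, is relatively very ample. (The references give freeness. Vanishing and Castelnuovo–Mumford regularity then give very ampleness.)

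**(Q5)** [LT, Thm. 2.1] For an ideal $I$ of a $d$-dimensional rational singularity and $j\ge1$, we have $\overline{I^{j+d-1}}\subset I^j$.

**(Q6)** [LX1, §2], [LWX, §2] The lc threshold of an $\mathfrak m_z$-primary ideal is computed by a Kollár component. This is the general form of the plt blow-up used in [Pr].

For any Kollár component, the extended Rees algebra of its valuation is finitely generated. Its spectrum $\mathcal Z\to\mathbb A^1$ has normal integral central fibre $Z_0$. The pair $(\mathcal Z,\mathcal D+Z_0)$ is plt, where $\mathcal D$ is the closure of $D\times\mathbb G_m$.

**(Q7)** [LX2, Lemma 2.18] Let $(Z,D)$ be an affine klt cone with a torus action, and let $\Omega$ be a generator of $r(K_Z+D)$ of weight $\chi$. For a Reeb vector $\zeta$, the weight valuation satisfies $A(\operatorname{wt}_\zeta)=\langle\chi,\zeta\rangle/r$.

## 3. Estimates from a bounded plt blow-up

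Estimates of the following kind are familiar from work on boundedness of singularities; compare [Zu]. We include the proof, which follows the pattern of [Pr, §3].

**Proposition 1.** Fix $d,q,\varepsilon$. There is $\kappa\ge1$ such that every $d$-dimensional klt germ $z\in(Z,D)$ with $qD$ integral and local volume at least $\varepsilon$ has the following properties.

1. The embedding dimension of $Z$ at $z$, $\operatorname{mult}_zZ$ and $\operatorname{mult}_z\operatorname{Supp}D$ are at most $\kappa$.
2. For $0\ne g\in\mathfrak m_z$, we have $\operatorname{lct}_z(Z,D;g)\ge1/(\kappa\operatorname{ord}_zg)$.

*Proof.* The case $d=1$ is clear, so let $d\ge2$. Here "bounded" means bounded in terms of $d,q,\varepsilon$. By (Q2), there is a plt blow-up $\mu:Z'\to Z$ with $a=A_{Z,D}(S)$ bounded above.

*The exceptional divisor.* Let $v$ be centred at a closed point $y\in S$. Since $(Z',D'+S)$ is lc, we have $v(S)\le A_{Z',D'}(v)$. Hence
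$$A_{Z,D}(v)=A_{Z',D'}(v)+(a-1)v(S)\le\max(1,a)\,A_{Z',D'}(v).$$
Also $\operatorname{vol}_Z(v)\le\operatorname{vol}_{Z'}(v)$. Therefore $\widehat{\operatorname{vol}}(y,Z',D')\ge\varepsilon/\max(1,a)^d$.

By (Q1) and (Q4), after shrinking $Z$, there is a bounded $k$ such that $k(K_Z+D)$ and $k(K_{Z'}+D')$ are Cartier and $-kS$ is very ample over $Z$. In particular $a\ge1/k$. Put
$$H=-S|_S,\qquad K_S+D_S=(K_{Z'}+D'+S)|_S\sim_{\mathbb Q}-aH.$$
Then $(S,D_S)$ is a $(1/k)$-lc log Fano pair. Let $\theta$ be as in (Q3). Counting sections with high multiplicity at a general point gives $(aH)^{d-1}\le((d-1)/\theta)^{d-1}$. Thus $H^{d-1}$ is bounded.

*Proof of (2).* Write $\mu^*\operatorname{div}g=eS+\Gamma$, where $e=\operatorname{ord}_Sg$. Then $\Gamma|_S\sim_{\mathbb Q}eH$. Put $c=\theta a/e$. By (Q3) and inversion of adjunction, $(Z',D'+S+c\Gamma)$ is lc near $S$. The coefficient of $S$ in the crepant pullback of $D+c\operatorname{div}g$ is $1-a+ce\le1$. Therefore
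$$\operatorname{lct}_z(g)\ge\theta a/e\ge\theta/(ke).$$

Let $I=\mu_*\mathcal O(-kS)$. Then $I\mathcal O_{Z'}=\mathcal O(-kS)$, so $\overline{I^j}=\{\operatorname{ord}_S\ge jk\}$. Applying (Q5) with $j=\operatorname{ord}_zg+1$ gives
$$e<k(\operatorname{ord}_zg+d)\le k(d+1)\operatorname{ord}_zg.$$
This proves (2).

*Proof of (1).* By (Q2), only $\operatorname{Supp}D$ remains. Its multiplicity is at most that of $I\mathcal O_{\operatorname{Supp}D}$, which is
$$k^{d-1}\,(S\cdot D'_{\rm red})\cdot H^{d-2}\le qk\,D_S\cdot(kH)^{d-2}\le qk\,(-K_S)\cdot(kH)^{d-2}.$$
By adjunction on a general curve section of $|kH|$, the last expression is at most $qk\,(2+(d-2)(kH)^{d-1})$. ∎

## 4. The relative anticanonical cone

In this section $(X,\Delta)\to Y$ is any log Fano fibration with $rL$ Cartier, and $o\in Y$ is a closed point. Put $C=\operatorname{Spec}R$. Let $z\in C$ be the point with ideal $\mathfrak m_o\oplus R_{>0}$.

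Let $p:P=\operatorname{Spec}_X\bigoplus_{r\mid m}\mathcal O(mL)\to X$ be the associated line bundle, with zero section $\Sigma\cong X$. The natural map $P\to C$ is proper and birational, and it is an isomorphism off $\Sigma$. The preimage of $z$ is $\pi^{-1}(o)\subset\Sigma$. Set
$$\Delta_P=p^*\Delta+(1-1/r)\Sigma,$$
and let $\Delta_C$ be its pushforward to $C$. The divisor $\Sigma$ survives on $C$ exactly when $\pi$ is birational.

A local generator $u$ of $\mathcal O(rL)$ is a fibre coordinate on $P$. Let $u^\vee$ be the dual $r$-canonical form on $X$. The form
$$\Omega=u\cdot u^\vee\wedge(du/u)^{\otimes r}$$
does not depend on $u$, and its divisor is $-r\Delta_P$. Hence $\Omega$ generates $r(K_C+\Delta_C)$, the map $(P,\Delta_P)\to(C,\Delta_C)$ is crepant, and $(C,\Delta_C)$ is klt. The form $\Omega$ has $m$-degree $r$. It is invariant under the canonical action of $\operatorname{Aut}(X,\Delta)$.

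**Proposition 2.** Suppose that $q\Delta$ is integral and $\widehat{\operatorname{vol}}(x,X,\Delta)\ge\varepsilon$ for all closed points $x\in\pi^{-1}(o)$. Then $\widehat{\operatorname{vol}}(z,C,\Delta_C)$ is at least a positive constant depending only on $n,q,r,\varepsilon$.

*Proof.* We count monomials, as in [Zh, Thm. 1.1]. By (Q4), $m_0L$ is very ample over $Y$ for some $m_0=m_0(n,r)$ divisible by $r$. Let $\kappa$ be the constant of Proposition 1 for $(n,q,\varepsilon)$.

Let $w$ be a valuation centred at $z$ with $A(w)<\infty$. Choose a closed point $x\in\pi^{-1}(o)\subset\Sigma$ in the closure of its centre on $P$.

Since $Y$ is affine, the sections of $m_0L$ generate $1$-jets at $x\in X$. By Noether normalization of the tangent cone, there are $s_0,\dots,s_n\in R_{m_0}$ with the following properties:

* $s_0(x)\ne0$;
* the functions $y_i=s_i/s_0$, for $1\le i\le n$, lie in $\mathfrak m_x$;
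* their classes in $\mathfrak m_x/\mathfrak m_x^2$ are algebraically independent in $\operatorname{gr}_{\mathfrak m_x}\mathcal O_{X,x}$.

The space $V_k\subset R$ of polynomials of degree at most $k$ in the $s_i$ then has dimension $\binom{k+n+1}{n+1}$.

Let $0\neq h\in V_k$. Its lowest homogeneous component is $s_0^jg(y)$, where $g\neq0$ has degree at most $j\le k$. Thus $\operatorname{ord}_xg\le k$. Near $x$, the pair $(P,\Delta_P)$ is the product of $(X,\Delta)$ with $(\mathbb A^1,(1-1/r)[0])$, and $s_0$ is a unit times $u^{m_0/r}$. Semicontinuity under scaling $u$, together with Proposition 1, gives
$$\operatorname{lct}_x(P,\Delta_P;h)\ge\min\Big\{\operatorname{lct}_x(X,\Delta;g),\frac1{jm_0}\Big\}\ge\frac1{\kappa m_0k}.$$

So $w(h)\le\kappa m_0kA(w)$, and $V_k$ injects into $R/\{w>\kappa m_0kA(w)\}$. Letting $k\to\infty$ gives
$$A(w)^{n+1}\operatorname{vol}(w)\ge(\kappa m_0)^{-(n+1)}.\qquad∎$$

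## 5. Estimates from K-semistability

In this section $((X,\Delta)\to Y,\xi)$ is K-semistable, $o$ is the vertex of $Y$, and $r$ is any positive integer with $rL$ Cartier. None of the estimates depends on $r$.

The torus $\widehat T=T\times\mathbb G_m$ acts on $C$, where $\mathbb G_m$ has weight $m/r$ on $R_m$. For $0\ne h\in R_{\ell,\beta}$ define
$$\deg h=\langle\beta,\xi\rangle+(n+1)\ell .$$

Let $s\ge0$ with $\lambda:=1-s\ell>0$, and put $k=\lceil sm\rceil$. For large $m$ we have the inclusion
$$h^kR_{m-k\ell}\subset R_m. \tag{2}$$
Writing $b=\langle\beta,\xi\rangle$, the definition of $\mathbb W$ gives
$$\lim_m|h^kR_{m-k\ell}|_m=e^{-sb}\lambda^n\,\mathbb W(\lambda\xi). \tag{3}$$

**Lemma 3.**

1. Let $T'\supset T$ be a torus acting effectively on $(X,\Delta)$. Then $\xi$ is the unique critical point, and the minimum point, of $\mathbb W$ on the Reeb cone of $T'$.
2. For $0\neq h\in R_{\ell,\beta}$ we have $\deg h\ge\ell$. If $h\in\mathfrak m_z$, then $\deg h>0$.

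*Proof.* (1) Since $R_0^T=\mathbb C$, the vector $\xi$ lies in the Reeb cone of $T'$. The product test configurations given by $\pm\eta\in N(T')$ show that $\xi$ is a critical point.

It remains to prove strict convexity. The Hessian of $\mathbb W$ in a direction $\eta\neq0$ is positive unless $\mathrm{DH}$ is supported on $\eta^\perp$. Since the action is effective, some $T'$-eigenvector $h\in R_{\ell,\beta}$ has $\langle\beta,\eta\rangle\ne0$. By (2), $\mathrm{DH}$ dominates $\lambda^n$ times its own pushforward under $x\mapsto s\beta+\lambda x$. So it cannot be supported on $\eta^\perp$.

(2) By part (1), $\mathbb W(\lambda\xi)\ge\mathbb W(\xi)$. Formulas (2) and (3) then give $e^{-sb}(1-s\ell)^n\le1$ for small $s\ge0$. Differentiating at $s=0$ gives $b\ge-n\ell$, which says that $\deg h\ge\ell$. If $\ell=0$ and $h\in\mathfrak m_z$, then $b>0$ because $\xi$ is a polarization. ∎

Thus $\deg$ is the weight function of a Reeb vector $\zeta$ on $C$. Since $\deg\Omega=r(n+1)$, (Q7) gives $A(\operatorname{wt}_\zeta)=n+1$. Hence every nonzero homogeneous $h\in\mathfrak m_z$ satisfies
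$$\operatorname{lct}_z(C,\Delta_C;h)\le\frac{n+1}{\deg h}. \tag{4}$$
We now prove a reverse inequality.

**Lemma 4.** Let $E$ be a $\widehat T$-invariant Kollár component over $z\in(C,\Delta_C)$. Put $w=\operatorname{ord}_E$ and $a=A(E)$. Then
$$a\,\mathbb W(\xi)\ge\lim_m\int_0^\infty\big|\{g\in R_m:w(g)\ge ym\}\big|_m\,dy .$$

*Proof.* Let $\mathcal R=\bigoplus_{j\in\mathbb Z}\{g\in R:w(g)\ge j\}\,t^{-j}$. Put $\mathcal C=\operatorname{Spec}\mathcal R$, with central fibre $C_0=\operatorname{Spec}\operatorname{gr}_wR$. The algebra $\mathcal R$ inherits the $m$-grading and the $T$-action. With respect to the $m$-grading, set
$$\mathcal X=\operatorname{Proj}\mathcal R,\qquad\mathcal Y=\operatorname{Spec}\mathcal R_0 .$$
Let $\Delta_{\mathcal X}$ be the closure of $\Delta\times\mathbb G_m$. We check that this is a special test configuration.

*The central fibre.* Both $\mathcal X$ and $\mathcal Y$ are flat over $\mathbb A^1$. By (Q6), $\mathcal R$ and $\operatorname{gr}_wR$ are finitely generated normal domains. So $X_0=\operatorname{Proj}\operatorname{gr}_wR$ is normal and integral. Moreover $H^0(X_0,\mathcal O(m))=\operatorname{gr}_wR_m$ for $m=0$ and for all sufficiently divisible $m>0$. Passing to $\operatorname{gr}_w$ does not change the $T$-weights, so $\xi$ is a Reeb vector on $Y_0$.

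*Singularities.* Consider the $\mathbb G_m$-quotient $\mathcal C\setminus V(\mathcal R_{>0})\to\mathcal X$. It is a principal bundle over $t\ne0$. It is also a principal bundle over the generic point of $X_0$, because $\operatorname{gr}_wR$ has nonzero elements in degrees $m$ and $m+r$ for large $m$.

For $F\in\mathcal R_m$ with $m>0$, the map $\mathbb G_m\times\{F=1\}\to\{F\ne0\}$ is étale. The slice $\{F=1\}$ is finite over the chart $D_+(F)\subset\mathcal X$, and étale over it in codimension one. By (Q6) and [KM, Prop. 5.20], the pair $(\mathcal X,\Delta_{\mathcal X}+X_0)$ is plt. As $X_0$ is Cartier, $(X_0,\Delta_{\mathcal X}|_{X_0})$ is klt.

*The anticanonical class.* The valuation $\operatorname{ord}_{C_0}$ is the Gauss extension of $w$ with $t\mapsto1$. Its log discrepancy over $(C,\Delta_C)\times\mathbb A^1$ is $a+1$. Therefore $\widetilde\Omega=t^{-ra}\Omega$ generates $r(K_{\mathcal C/\mathbb A^1}+\Delta_{\mathcal C})$. It has $m$-degree $r$, $T$-weight $0$ and $\eta$-weight $ra$.

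Trivialize the vertical tangent bundle of the principal bundle by the Euler field. Then $F\mapsto F\,\widetilde\Omega^{-m/r}$ defines an isomorphism
$$\mathcal O_{\mathcal X}(m)\cong\mathcal O_{\mathcal X}\big(-m(K_{\mathcal X/\mathbb A^1}+\Delta_{\mathcal X})\big)$$
outside codimension two. For sufficiently divisible $m$, it extends to all of $\mathcal X$ by reflexivity. So the right-hand side is ample, and we have a special test configuration.

*The Futaki invariant.* The isomorphism above preserves $T$-weights and lowers $\eta$-weights by $am$. Thus $\operatorname{gr}_w^jR_m$ has canonical $\eta$-weight $j-am$, and
$$0\le\operatorname{Fut}=\lim_m m^{-n}\sum_{\alpha,j}\Big(a-\frac jm\Big)e^{-\langle\alpha,\xi\rangle/m}\dim\operatorname{gr}_w^jR_{m,\alpha}.$$
Writing $j/m=\int_0^{j/m}dy$ gives the lemma. ∎

The next statement is a weighted, noncompact analogue of the Fujita–Odaka bound on the $\alpha$-invariant of a K-semistable Fano variety [FO].

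**Proposition 5.** Let $k>0$, and let $0\ne h\in R$ be a sum of homogeneous elements with $\deg\le k$. Then
$$\operatorname{lct}_z(C,\Delta_C;h)\ge\frac1{(n+2)k}.$$

*Proof.* A general one-parameter subgroup of $\widehat T$ degenerates $h$ to one of its homogeneous components. By semicontinuity, we may assume that $h\in R_{\ell,\beta}\cap\mathfrak m_z$. Put $b=\langle\beta,\xi\rangle$. By the definition of $\deg$ and Lemma 3, we have $b\le k$ and $\ell\le k$.

Let $E$ be an invariant Kollár component. The subspace in (2) lies in $\{\operatorname{ord}_E\ge sm\operatorname{ord}_Eh\}$. Substitute $y=s\operatorname{ord}_Eh$ in Lemma 4. Fatou's lemma, formula (3) and the inequality $\mathbb W(\lambda\xi)\ge\mathbb W(\xi)$ give
$$\frac{A(E)}{\operatorname{ord}_Eh}\ge\int_0^{1/k}e^{-sb}(1-s\ell)^n\,ds\ge\int_0^{1/k}(1-sk)^{n+1}\,ds=\frac1{(n+2)k}.$$

Let $\mathfrak a_i=(h)+\mathfrak m_z^i$. By (Q6), a Kollár component $E_i$ computes $\operatorname{lct}(\mathfrak a_i)$. On an equivariant log resolution, $E_i$ is a monomial valuation along an invariant stratum. So $E_i$ is $\widehat T$-invariant, and
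$$\operatorname{lct}(\mathfrak a_i)\ge\frac{A(E_i)}{\operatorname{ord}_{E_i}h}\ge\frac1{(n+2)k}.$$

For any divisor $F$ centred at $z$, we have $\operatorname{ord}_F\mathfrak a_i=\operatorname{ord}_Fh$ when $i\gg0$. Hence $A(F)/\operatorname{ord}_Fh\ge1/((n+2)k)$. Taking the infimum over $F$ completes the proof. ∎

We also need a local-to-global volume comparison. Inequalities of this kind go back to Fujita and Liu; for weighted volumes, compare [SZ, §6].

**Corollary 6.** For every closed point $x\in\pi^{-1}(o)$,
$$\mathbb W(\xi)\le(n+2)^ne^{n+1}\,\widehat{\operatorname{vol}}(x,X,\Delta).$$

*Proof.* Let $v$ be centred at $x$ with $A(v)<\infty$, and let $y>-n-1$. Take a nonzero $h\in\bigoplus_{\langle\alpha,\xi\rangle\le ym}R_{m,\alpha}$, with local equation $g$ at $x$. Pulling back to $P$ shows that $\operatorname{lct}_x(X,\Delta;g)\ge\operatorname{lct}_z(C,\Delta_C;h)$. Proposition 5 gives
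$$v(g)\le(n+2)(y+n+1)\,mA(v).$$
Counting dimensions, we get
$$\mathrm{DH}\{\langle\cdot,\xi\rangle<y\}\le\frac{(n+2)^n(y+n+1)^n}{n!}\,A(v)^n\operatorname{vol}(v).$$
By Lemma 3, the left side vanishes for $y\le-n$. Integrate against $e^{-y}dy$ over $(-n-1,\infty)$ and take the infimum over $v$. ∎

## 6. Proof of Theorem A

All bounds in this section depend only on $n,q,\varepsilon$.

**Step 1: the cone.** By Corollary 6, the local volumes of $(X,\Delta)$ along $\pi^{-1}(o)$ are bounded below. By (Q1), there is a fixed $r$ such that $rL$ is Cartier along $\pi^{-1}(o)$. The image in $Y$ of the non-Cartier locus is closed and invariant, and it misses $o$. So it is empty.

Form $(C,\Delta_C)$ using this $r$. Then $r\Delta_C$ is integral. By Proposition 2, we can apply Proposition 1 to $z\in(C,\Delta_C)$ with a uniform constant $\kappa$.

**Step 2: generators.** Choose homogeneous $h_1,\dots,h_s$ lifting a basis of $\mathfrak m_z/\mathfrak m_z^2$. Then $s\le\kappa$. The $h_i$ generate $R$, because $\deg$ is a positive grading. Since $\operatorname{ord}_zh_i=1$, we have
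$$1/\kappa\le\operatorname{lct}_z(C,\Delta_C;h_i)\le1.$$
Proposition 5 and inequality (4) now give the key estimate
$$\frac1{n+2}\le\deg h_i\le(n+1)\kappa. \tag{5}$$
By Lemma 3, the $m$-degrees $m_i$ of the $h_i$ are bounded as well.

**Step 3: equations.** Embed $C\subset\mathbb A^s$ by the $h_i$. Let $Z$ be either $C$ or $\operatorname{Supp}\Delta_C$, with graded coordinate ring $Q$.

By (5), a polynomial of degree at most $k$ in the $h_i$ has homogeneous components with $\deg\le(n+1)\kappa k$. An element of $\mathfrak m_z^jQ$ has homogeneous components with $\deg\ge j/(n+2)$. Put $\kappa'=(n+1)(n+2)\kappa$. It follows that the image in $Q$ of the polynomials of degree at most $k$ injects into $Q/\mathfrak m_z^jQ$ whenever $j>\kappa'k$.

So the projective closure of $Z$ has degree at most $(\kappa')^{\dim Z}\operatorname{mult}_zZ$. This is bounded by Proposition 1.

Let $I_0$ be the ideal of $C$. For $1\le j<r$, let $I_j$ be the ideal of the reduced union of the components of $\Delta_C$ with coefficient $j/r$. Reduced equidimensional subschemes of $\mathbb P^s$ of bounded degree form a bounded family. Hence all the $I_j$ are generated by their intersections with the space $U$ of polynomials of degree at most some fixed number.

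The tuple $(I_j\cap U)_j$ is a point $b$ in one of finitely many products of Grassmannians.

**Step 4: the torus.** The diagonal torus $\mathbb G_m^s$ acts on these products with finitely many stabilizer subgroups. Let $\mathbb T$ be the identity component of the stabilizer of $b$. It contains $\widehat T$ and acts on $(C,\Delta_C)$.

Let $\chi_i$ be the $\mathbb T$-weight of $h_i$. The units of $R$ are constant, so $\Omega$ is a $\mathbb T$-eigenvector, of some weight $\chi$. By (Q7), $\chi$ is positive on the Reeb cone of $\mathbb T$ on $C$. Therefore $\chi=\sum c_i\chi_i$ with real numbers $c_i\ge0$. Pairing with $\zeta$ and using (5) gives
$$\sum c_i\le r(n+1)(n+2).$$
So there are finitely many possibilities for $\chi$.

The torus $\mathbb T$ acts on $(X,\Delta)$, since $X=\operatorname{Proj}R$. An element acting trivially on $X$ acts on $\mathcal O(rL)$ by a unit of $R_0$, which is a constant. So the kernel of this action is the grading torus $\mathbb G_m$, on which $\chi$ has weight $1$.

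Thus $\mathbb T=T'\times\mathbb G_m$, where $T'=\ker\chi$. The torus $T'$ contains $T$ and acts effectively on $X$. Its action on $R$ is the canonical one, because it fixes $\Omega$.

**Step 5: families.** After dividing into finitely many cases, we may fix $s$, the $m_i$, $\mathbb T$, $\chi$ and the product of Grassmannians. Let $B$ be an irreducible component of the closure of the set of points $b$ that occur. By Noetherian induction, we may replace $B$ by any dense open subset. In particular, we may assume that $B$ is smooth.

The universal subspaces define $\mathbb T$-invariant closed subschemes of $\mathbb A^s\times B$, which we may assume are flat over $B$. Take $\operatorname{Proj}$ for the $m$-grading, and $\operatorname{Spec}$ of the degree-zero part. Both operations commute with base change. We obtain a flat family
$$(\mathcal X,\Delta_{\mathcal X})\to\mathcal Y\to B$$
with a fibrewise action of $T_B=T'$. Its fibres over a dense set of points are the given fibrations.

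We now shrink $B$ three times.

* Normality and irreducibility of fibres are constructible conditions. So we may assume that all the cones are normal and irreducible.
* The sheaf $\mathcal O(r(K_{\mathcal X/B}+\Delta_{\mathcal X}))$ generically commutes with base change, and it is invertible on a dense set of fibres. So we may assume that it is invertible. A fibrewise log resolution lets us assume that all fibres are klt.
* The locus in $\mathcal Y$ over which $-(K_{\mathcal X/B}+\Delta_{\mathcal X})$ is ample is open and invariant. We may assume that it contains the vertex section. It is then all of $\mathcal Y$.

Thus we have a flat $\mathbb Q$-Gorenstein family of log Fano fibrations.

**Step 6: the polarization.** The $\chi_i$ lie in an open half-space. So each $\mathbb T$-weight space of the universal coordinate ring is a finite flat $\mathcal O_B$-module. Therefore the numbers $\dim R_{m,\alpha}$, for characters $\alpha$ of $T'$, are constant on $B$.

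These numbers determine the Reeb cone of $T'$ and the function $\mathbb W$ on it. By Lemma 3(1), $\xi$ is the unique critical point of this function. So all the given fibrations parametrized by $B$ have the same vector $\xi=\xi_B$ and the same weighted volume. ∎

## 7. Proof of Theorem B

We use three facts about an $n$-dimensional shrinker $(X,\omega,f)$.

* It carries the structure of a polarized Fano fibration $X\to Y$, polarized by $\xi=J\nabla f$ [SZ].
* This fibration is K-polystable, hence K-semistable. This is [EZ, Thm. 1.3] for noncompact $X$, and [BW] for compact $X$.
* Its weighted volume is at least a positive constant depending only on $n$ [Zh, Thm. 1.1].

**(1)** Run the proof of Theorem A for the set of shrinkers. In Step 5 the smooth fibres are dense, so we may assume that $\mathcal X\to B$ is smooth.

After shrinking $B$ again, resolution of singularities gives a smooth projective compactification of $\mathcal X$ over $B$ whose boundary has relative simple normal crossings. By Ehresmann's theorem for such pairs, $\mathcal X\to B$ is a $C^\infty$ fibre bundle. There are finitely many bases $B$, and each is connected. This proves (1).

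**(2)** Fix one family. Let $\mathcal F\subset\mathcal X$ be the fixed locus of the subtorus generated by $\xi_B$. It is smooth over $B$. It is also proper over $B$, because it lies over the vertex section of $\mathcal Y$.

Hence the following data are locally constant on $B$:

* the components $F$ of $\mathcal F_b$, as compact oriented manifolds;
* the classes $c_1(\mathcal X_b)|_F$;
* the weights of $\xi_B$ on the normal bundle of $F$;
* the Chern classes of the weight subbundles of that normal bundle.

Suppose that $\mathcal X_b$ carries a shrinker with soliton field $\xi_B$. Then $\mathcal F_b$ is the critical set of $f$. By (1), we have $[\omega|_F]=2\pi c_1(\mathcal X_b)|_F$ and $f|_F=-\Delta_\omega f|_F$. The latter is determined by the weights of $\xi_B$ at $F$. So the set of critical values of $f$ depends only on $B$.

The function $f$ is a Hamiltonian for $\xi$, and it is proper and bounded below [CZ]. The noncompact Duistermaat–Heckman formula [PW, §2] therefore applies, as in [Zh, §2]. For $\tau>0$, it expresses
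$$\int_Xe^{-\tau f}\,\frac{\omega^n}{n!}$$
in terms of $f|_F$, $[\omega|_F]$, and the weights and Chern classes listed above. So this Laplace transform depends only on $B$. The same is then true of the measure $f_*(\omega^n/n!)$.

The entropy equals $\log\big((2\pi)^{-n}\int_X e^{-f}\omega^n/n!\big)-n$, so it is determined by this measure.

Finally, let $k=\dim Y$. By [CZ], the function $\sqrt{2(f+n)}-d(p,\cdot)$ is bounded. By [Zh, §2],
$$\lim_{\rho\to\infty}\frac{\operatorname{Vol}B(p,\rho)}{\rho^{2k}}=\lim_{\rho\to\infty}\frac{\operatorname{Vol}\{2(f+n)<\rho^2\}}{\rho^{2k}}\in(0,\infty).$$
The right-hand side is again determined by $f_*(\omega^n/n!)$. So it takes finitely many positive values. ∎
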